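\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Zeroes}{Zeroes}
\newcommand{\Spinc}{\Spin^c}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
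\newcommand{\kl}{\mathfrak{l}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\kr}{\mathfrak{r}}
\newcommand{\ks}{\mathfrak{s}}
\newcommand{\kz}{\mathfrak{z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Wedge}{{\textstyle\bigwedge}}

\begin{document}

\title{Quantisation, reduction and amenability\\ for proper actions with noncompact orbit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hochs and Mathai conjectured that quantisation commutes with reduction for proper Hamiltonian actions when neither the group nor the orbit space is compact. They proved this for large powers of the prequantum line bundle. We settle the problem for the line bundle itself. For every Lie group, and proper moment maps, the invariant index of the deformed Dirac operator is the quantisation of the reduced space plus local contributions from an explicit family of elliptic coadjoint orbits. This family is empty if the identity component of the group is amenable, and among linear groups these are the only ones for which the conjectured equality always holds. For $\SL(2,\R)$ it fails on a connected manifold whose reduced space is a point. We also show that the $\Spinc$-version needs no correction, for any Lie group, at admissible coadjoint orbits of maximal dimension, provided that generic stabilisers are Abelian.
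\end{abstract}

\tableofcontents

\section{Introduction}

Let a Lie group $G$ act properly on a symplectic manifold $(M,\omega)$, with moment map $\mu\colon M\to\kg^*$ and equivariant prequantum line bundle $L$. If $M$ and $G$ are compact, let $Q(M)^G$ be the invariant part of the index of the Dirac operator on $\Wedge^{0,*}T^*M\otimes L$. The \emph{quantisation commutes with reduction} principle of Guillemin and Sternberg, proved in \cite{Meinrenken,TZ}, is the equality
\begin{equation}\label{eq QR}
Q(M)^G=Q(M_0),\qquad M_0:=\mu^{-1}(0)/G.
\end{equation}

This has been extended in two directions. If only $G$ is compact, one deforms the Dirac operator by the vector field that $\mu$ generates. For proper moment maps, \eqref{eq QR} is then part of the solution of Vergne's conjecture by Ma and Zhang \cite{MaZhang}; see also \cite{Paradan}. If only $M/G$ is compact, then \eqref{eq QR} was conjectured by Hochs and Landsman \cite{HL}. Mathai and Zhang \cite{MZ} proved it for large powers of $L$, and for $L$ itself if $\kg$ has an invariant inner product.

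Even a free particle in $\R^n$ lies outside both settings. Hochs and Mathai \cite{HM} defined $Q(M)^G$ when both $G$ and $M/G$ are noncompact, using a family of inner products on $\kg$ parametrised by $M$. Their Conjecture 1.2 is that \eqref{eq QR} holds whenever $0$ is a regular value of $\mu$ and the deforming vector field has cocompact zeroes. They proved this for large powers of $L$. Table \ref{table intro} summarises the situation.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
 & $M/G$ compact & $M/G$ noncompact\\
\hline
$G$ compact & exact \cite{Meinrenken,TZ} & exact \cite{MaZhang,Paradan}\\
\hline
$G$ arbitrary & large powers of $L$ \cite{MZ} & large powers of $L$ \cite{HM}\\
\hline
\end{tabular}
\caption{Earlier versions of \eqref{eq QR}}\label{table intro}
\end{table}

For almost connected $G$, with maximal compact subgroup $K$, Hochs and Song \cite{HS2} study a refinement of this index, with values in the completed representation ring of $K$. They obtain an exact $\Spinc$-version of \eqref{eq QR} for reductive groups, when the moment map sends a global slice into $\kk^*$. Other exact results in which the data are induced from $K$ are in \cite{Hochs,HS3}. Hochs and Song single out the remaining case, where $G$ and $M/G$ are noncompact and the deformation does not come from $K$, as the one that earlier index theory does not reach. That case is the subject of this paper.

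Our main result, Theorem \ref{thm main}, holds for all Lie groups, with any number of components. For proper moment maps, it states that
\[
Q(M)^G=Q(M_0)+\sum_{\cO}\delta(M,\cO).
\]
The terms $\delta(M,\cO)$ are local, and $\cO$ runs over certain explicit elliptic orbits of the quotient of $\kg$ by its nilradical, which we call \emph{small}. There are no small orbits if the identity component $G^0$ is amenable. So \eqref{eq QR} holds for all solvable groups, motion groups and minimal parabolic groups, for example. For linear groups, amenability of $G^0$ is also necessary (Theorem \ref{thm amenable}). The conjecture in its original form is therefore false, and Proposition \ref{prop SL2} shows that it remains false if one requires $M$ to be connected and $M_0$ to be nonempty. This fits with the fact that the trivial representation of $G^0$ is tempered exactly if $G^0$ is amenable.

One then expects no corrections at generic coadjoint orbits. Theorem \ref{thm Spinc} confirms this for $\Spinc$-quantisation and every Lie group. There reduction at an orbit is defined by the shifting trick, as in \cite{HM}. We do not identify the resulting index with a multiplicity in a Hilbert space.

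Tian and Zhang's estimate \cite{TZ} uses that the deforming vector field is Hamiltonian, which fails without an invariant inner product. This is why large powers were needed in \cite{MZ,HM}. We collapse the orbits by a Cheeger deformation \cite{Cheeger}, which removes the derivative of the deformation from the estimate. What remains is a function of isotropy weights, introduced for compact groups by Paradan and Vergne \cite{PV}. We control that function by rescaling the deformation along the nilradical.

\section{Preliminaries}

Throughout, $G$ is a Lie group acting properly on a manifold $M$. For $X\in\kg$, we write $v^X_m=\frac{d}{dt}\big|_{t=0}\exp(-tX)m$. An equivariant map $\psi\colon M\to\kg$ defines the invariant vector field $v^\psi_m=v_m^{\psi(m)}$, which vanishes where $\psi(m)\in\kg_m$. Further notation is in Appendix \ref{app}.

\subsection{The invariant index}

We recall the index of \cite{HM,Braverman}. Let $\cE$ be a $\Z_2$-graded equivariant Clifford module for a complete invariant metric. Let $D$ be the Dirac operator of an invariant Clifford connection $\nabla$. For an invariant section $s$, set $\|s\|_T=\|\phi s\|_{L^2}$, where $\phi$ is a cutoff function for the action. If $G$ is not unimodular, invariance is twisted by a square root of the modular character, in such a way that $\|s\|_T$ is independent of $\phi$ and $D$ is symmetric. (See the appendix to \cite{MZ}.) Invariant sections satisfy
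\begin{equation}\label{eq inv}
\nabla_{v^X}s=-a(X)s+r(X)s.
\end{equation}
Here $r(X)\in\R$ comes from the twist, and $a(X)$ is a skew-adjoint endomorphism. If $X\in\kg_m$, then $a(X)_m$ is the isotropy action of $X$ on $\cE_m$.

Suppose that the set $Z$ of zeroes of $v=v^\psi$ is cocompact. For a positive invariant function $f$, set $D_t=D-it\,c(fv)$. Writing $\kappa(A)=\sum_jc(e_j)c(Ae_j)$ for an orthonormal frame $(e_j)$, we have
\begin{equation}\label{eq square}
D_t^2=D^2+t^2f^2\|v\|^2-it\,\kappa(\nabla(fv))+2it\,\nabla_{fv}.
\end{equation}
On invariant sections, the coefficient of $t$ is an endomorphism, bounded by $\Theta\cdot(f+\|df\|)$ for an invariant function $\Theta$. This remains true if we add an odd, self-adjoint, invariant endomorphism to $D$, which we allow. Choose $f$ so that
\[
\frac{f^2\|v\|^2}{1+\Theta\cdot(f+\|df\|)}\to\infty
\]
at infinity in $M/G$. (Take $1/f$ to be a combination of an invariant partition of unity with small enough coefficients.) Then for $t\geq1$,
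\begin{equation}\label{eq est}
\|D_ts\|_T^2\geq\|Ds\|_T^2+\tfrac12t^2\|c(fv)s\|_T^2-Ct\|s\|_T^2.
\end{equation}
So on invariant sections, the self-adjoint operators $D_t$ have a common domain and compact resolvents. Their common graded index is denoted by $\ind^G(\cE,\psi)\in\Z$. We include a short proof of the two properties we need; compare \cite{Braverman}.

\begin{lemma}\label{lem excision}
The index depends only on the restriction of the data to an invariant neighbourhood of $Z$. It is invariant under homotopies of the metric, the Clifford action, $D$ and $\psi$ during which the zeroes stay in a cocompact set.
\end{lemma}

\begin{proof}
A deformation over a cocompact set gives a continuous path of Fredholm operators with fixed domain, and so preserves the index. In particular, we may take $f=1$ near $Z$.

Let $D_t$ and $D'_t$ agree on a neighbourhood $U$ of their common zero set $Z$, and let $R_t,R'_t$ be their resolvents at $\pm i$. Extend these by zero to the direct sum of the section spaces over $U$ and over its two complements. By \eqref{eq est}, multiplying either resolvent by a bounded invariant function that vanishes near $Z$ gives an operator of norm $O(t^{-1/2})$. Let $\chi$ be invariant, equal to $1$ near $Z$, and cocompactly supported in $U$. Then
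\[
\chi R'_t-R_t\chi=R_t\,c(d\chi)\,R'_t,
\]
so $\|R_t-R'_t\|\to0$. The graph projections of $D_t^+$ and $(D'_t)^+$ are therefore eventually at distance less than $1$, and the indices agree.

Given a homotopy with parameter in $[0,1]$, choose $\chi$ equal to $1$ near all zeroes, and use the parameter $\chi(m)$ at the point $m$. The resulting data are a cocompact deformation of the initial data, and agree with the final data near their zeroes.
\end{proof}

Every open and closed invariant subset of $Z$ thus has a \emph{local index}, and local indices add up to $\ind^G(\cE,\psi)$.

\subsection{Slices and two model operators}\label{sec slices}

Suppose $M=G\times_HN$, with $H$ compact. Choose an $H$-invariant inner product on $\kg$, and a metric for which $TM|_N=TN\oplus\kh^\perp$ is an orthogonal sum. Invariant sections correspond to $H$-invariant sections on $N$. By \eqref{eq inv}, the operator $D$ becomes a Dirac operator $D^N$ on $\cE|_N$ plus an endomorphism. So $\ind^G(\cE,\psi)$ is the index of $D^N-ic(fv^\psi)$ on $H$-invariant sections. If $G$ is almost connected and $H=K$, this is the operator in the induction theorem \cite[Theorem 3.2]{HS2}. Hence $\ind^G(\cE,\psi)$ is then the multiplicity of the trivial representation in the $G$-index of Hochs and Song; see also \cite{HS3}.

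We will use two standard harmonic oscillator computations, for the module of $(0,*)$-forms.
\begin{enumerate}
\item[(M1)] Let $W$ be Euclidean, and take $v_\zeta=i\zeta$ along $W\subset W\oplus iW$. The $L^2$-kernel of $D^W-ic(v)$ is spanned by a Gaussian of degree zero, which is invariant under the orthogonal group.
\item[(M2)] Let the circle act on $\C$ with weight $w\neq0$, and let $\psi$ be its generator. The graded $L^2$-kernel of $D-ic(v^\psi)$ has character $\sum_{j\geq0}x^{-jw}$ if $w<0$, and $-\sum_{j\geq1}x^{jw}$ if $w>0$.
\end{enumerate}

\subsection{Moment maps and reduced spaces}\label{sec reduced}

There are two settings. In the \emph{symplectic setting}, $L$ has an invariant Hermitian connection for which $\omega=i(\nabla^L)^2$ is symplectic. We define $\mu$ by
\[
i\langle\mu,X\rangle=\cL_X-\nabla^L_{v^X},
\]
and take $\cE=\Wedge^{0,*}T^*M\otimes L$, for an invariant compatible almost complex structure. In the \emph{$\Spinc$-setting}, $M$ is even-dimensional and $\cE$ is any equivariant spinor bundle. Then $2\mu$ is defined by the same formula, for an invariant Hermitian connection on the determinant line bundle.

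In both settings, $\langle\mu,X\rangle$ is locally constant on $\Zeroes(v^X)$. So if $m'$ lies in a linear slice at $m$, then
\begin{equation}\label{eq slice}
\kg_{m'}\subset\kg_m\qquad\text{and}\qquad\mu(m')|_{\kg_{m'}}=\mu(m)|_{\kg_{m'}}.
\end{equation}

A \emph{family of inner products} is a smooth, $G$-invariant metric on the vector bundle $M\times\kg$. It turns $\mu$ into an equivariant map $\mu^*\colon M\to\kg$. If $v^{\mu^*}$ has cocompact zeroes, we set
\[
Q(M)^G:=\ind^G(\cE,\mu^*).
\]
By \eqref{eq slice}, the set $\mu^{-1}(0)$ has an invariant open neighbourhood $U_0$ on which $\mu(m)|_{\kg_m}=0$. Since $\langle\mu,\mu^*\rangle=\|\mu\|^2$, the zeroes of $v^{\mu^*}$ in $U_0$ form exactly $\mu^{-1}(0)$, for every family. We define $Q(M_0)$ to be the local index of this set. It is independent of the family, by Lemma \ref{lem excision}.

Suppose that $0$ is a regular value and $G$ acts locally freely on $\mu^{-1}(0)$. (The second condition follows from the first in the symplectic setting.) Then $Q(M_0)$ is the usual index on the orbifold $M_0$, as in \cite[Section 3]{TZ} and \cite{MZ}. Indeed, a neighbourhood of $M_0$ in $M/G$ is a vector bundle with fibre $\kg^*$, on which $\cE$ is the tensor product of the spinor bundle of $M_0$ and $\Wedge\kg_\C$. By Lemma \ref{lem excision}, we may use the sum of the horizontal lift of the Dirac operator on $M_0$ and the fibrewise operator (M1). These anticommute, so the kernel is the kernel on $M_0$.

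\section{The results}

\subsection{Small orbits and proper moment maps}

Let $\kn$ be the largest nilpotent ideal in $\kg$. Set $\kl=\kg/\kn$, and write $\bar X$ for the image of $X\in\kg$. Every derivation of $\kg$ maps the radical into $\kn$. So $\kl$ is reductive, and the identity component of $\Aut(\kg)$ acts trivially on its centre $\kz$. Since $\Aut(\kg)$ has finitely many components, it preserves an inner product on $\kz$. Let $B$ be the direct sum of this inner product and minus the Killing form of $[\kl,\kl]$. This is a $G$-invariant form on $\kl$.

By a Cartan involution $\theta$ of $\kl$, we mean one of $[\kl,\kl]$, extended by the identity on $\kz$. We write $\kl=\kk\oplus\kp$ for its eigenspace decomposition, and
\[
|X|_\theta^2:=B(\bar X,\theta\bar X),\qquad X\in\kg.
\]
The Cartan involutions form a complete, simply connected manifold of nonpositive curvature. By choosing fixed points on slices and taking barycentres, we obtain smooth equivariant families $(\theta_m)_{m\in M}$ of Cartan involutions. Each $\theta_m$ commutes with $G_m$, and hence is the identity on $\bar\kg_m$.

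\begin{definition}\label{def proper}
A family of inner products is \emph{controlled} if there are such a family $(\theta_m)$ and a constant $C$ with $|X|_{\theta_m}\leq C\|X\|_m$ for all $X$ and $m$. It is a \emph{Cartan family} if the quotient norm on $\kl$ equals $|\cdot|_{\theta_m}$. We call $\mu$ \emph{proper} if the family is controlled and $\|\mu\|$ is a proper function on $M/G$.
\end{definition}

The families in \cite[Section 4.4]{HS2}, obtained by translating one inner product from a global slice, are controlled. For compact $G$ and a constant family, properness has its usual meaning. It holds automatically if $M/G$ is compact.

\begin{definition}
A coadjoint orbit is \emph{small} if it contains $B(\gamma,\cdot)\in\kl^*\subset\kg^*$, where $\gamma\in\kk$ for some Cartan involution, and
\begin{equation}\label{eq small}
0<B(\gamma,\gamma)\leq\tfrac12\tr_\kp|\gamma|.
\end{equation}
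A point $m\in M$ is \emph{critical} if $\mu(m)=B(\gamma,\cdot)$ for some $\gamma\in\bar\kg_m$. For a coadjoint orbit $\cO$, let $C_\cO$ be the set of critical points in $\mu^{-1}(\cO)$.
\end{definition}

Neither notion involves a family of inner products. For semisimple $G$, the right hand side of \eqref{eq small} is the sum of the positive weights of $\gamma$ on $\kp_\C$, and the critical points are those of the Casimir function of $\mu$.

\subsection{Quantisation and reduction}

\begin{theorem}\label{thm main}
Let $G$ be any Lie group. In the symplectic setting, suppose that $\mu$ is proper and that $v^{\mu^*}$ has cocompact zeroes. Then $C_\cO$ is nonempty for only finitely many small orbits $\cO$, and
\[
Q(M)^G=Q(M_0)+\sum_{\cO\text{ small}}\delta(M,\cO).
\]
The integer $\delta(M,\cO)$ depends only on the restriction of $(M,\omega,L)$ to an invariant neighbourhood of $C_\cO$, and is zero if $C_\cO$ is empty. In particular, $Q(M)^G$ is the same for all families of inner products that satisfy the hypotheses.
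\end{theorem}

\begin{theorem}\label{thm amenable}
If $G^0$ is amenable, then $Q(M)^G=Q(M_0)$ under the hypotheses of Theorem \ref{thm main}.

If $G^0$ is not amenable, and its Levi subgroups have finite centre, then there is an action satisfying these hypotheses, with $0$ a regular value of $\mu$, for which $Q(M)^G-Q(M_0)=\pm1$.
\end{theorem}

The condition on the centre holds for all linear groups. It cannot be dropped: the universal cover of $\SL(2,\R)$ has no nontrivial compact subgroups, so all critical points of its actions lie in $\mu^{-1}(0)$.

\begin{proposition}\label{prop SL2}
For $G=\SL(2,\R)$, there is a connected six-dimensional manifold satisfying the hypotheses of Theorem \ref{thm main}, such that $\mu^{-1}(0)$ is a single free orbit, and
\[
Q(M)^G=2,\qquad Q(M_0)=1.
\]
\end{proposition}

\begin{remark}
Replacing $L$ by $L^p$ does not change the critical points. So Theorem \ref{thm main} makes the large powers in \cite{MZ,HM} explicit for proper moment maps. It is enough that $2p\,B(\gamma,\gamma)>\tr_\kp|\gamma|$ at all critical points with $\gamma\neq0$.
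\end{remark}

Now consider the $\Spinc$-setting. Call an orbit $\cO=\Ad^*(G)\xi$ \emph{admissible} if $i\xi|_{\kg_\xi}$ integrates to a unitary character of the metaplectic double cover of $G_\xi$ that is nontrivial on the kernel of the covering. The proper $G$-manifold $M\times\cO^-$ then has an equivariant $\Spinc$-structure with moment map $(m,\xi)\mapsto\mu(m)-\xi$. Its reduced space is $M_\cO=\mu^{-1}(\cO)/G$. We give $M\times\cO^-$ the pullback of any family of inner products on $M$.

\begin{theorem}\label{thm Spinc}
Let $G$ be any Lie group. Suppose that $\kg_m$ is Abelian for $m$ in a dense subset of $M$. Let $\cO$ be an admissible orbit with Abelian stabiliser algebras, and suppose that the deforming vector field on $M\times\cO^-$ has cocompact zeroes. Then
\[
Q(M\times\cO^-)^G=Q(M_\cO).
\]
\end{theorem}

All orbits of maximal dimension have Abelian stabiliser algebras, by a theorem of Duflo and Vergne \cite{DV}. For compact groups, Theorem \ref{thm Spinc} goes back to \cite{PV,HSDuke}.

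\section{A vanishing result}

Let $\cE$ be an equivariant spinor bundle. Suppose $\beta\in\kg_m$ acts on the determinant line at $m$ by $2i\,\ell(m,\beta)$. Following \cite{PV}, set
\[
d(m,\beta):=\ell(m,\beta)+\tfrac14\tr_{T_mM}|\beta|-\tfrac12\tr_\kg|\beta|.
\]
In the next result, $\psi$ need not be related to a moment map.

\begin{proposition}\label{prop vanishing}
Let $\psi\colon M\to\kg$ be smooth and equivariant. Let $Z$ be an invariant, cocompact, open and closed subset of $\Zeroes(v^\psi)$. If $d(m,\psi(m))>0$ for all $m\in Z$, then the local index of $Z$ is zero.
\end{proposition}

By Lemma \ref{lem excision}, we may assume that $Z$ is the whole zero set of $v=v^\psi$, and that $f=1$ near $Z$.

\subsection{A local estimate}

For $m\in Z$ and $\beta=\psi(m)$, consider the linearisations
\[
A=(\nabla v)_m,\qquad S=(\nabla v^\beta)_m.
\]
These endomorphisms of $T_mM$ do not depend on the metric. Their trace norms may, and so may
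\[
E(m):=2\ell(m,\beta)+\|A\|_1-\|A-\tfrac12S\|_1.
\]

\begin{lemma}\label{lem local}
If $E>0$ on $Z$, then $\ind^G(\cE,\psi)=0$.
\end{lemma}

\begin{proof}
Fix $m\in Z$ and $\eta>0$. As in \cite{MZ}, consider $u=\chi s$, where $s$ is invariant and $\chi$ is a real-valued function supported in a small ball around $m$.

Choose a local orthogonal endomorphism $O$ of $TM$ with $O_mA=|A|$. The divergence of $Ov$ at $m$ is $\|A\|_1$. If the ball is small enough, integration by parts gives
\begin{equation}\label{eq osc}
t(\|A\|_1-\eta)\|u\|^2\leq-2t\operatorname{Re}(\nabla_{Ov}u,u)\leq\|\nabla u\|^2+t^2\|c(v)u\|^2.
\end{equation}

The element $\beta$ acts on $T_mM$ by $-S$, so $a(\beta)_m=-\frac14\kappa(S)+i\ell(m,\beta)$. By \eqref{eq inv}, the sections $\nabla_vu$ and $-a(\psi)u$ differ by a real multiple of $s$. That difference does not contribute to $\operatorname{Re}(2i\nabla_vu,u)$. So in $\operatorname{Re}(D_t^2u,u)$, the coefficient of $t$ in \eqref{eq square} may be replaced by an endomorphism whose value at $m$ is
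\[
-i\kappa(A-\tfrac12S)+2\ell(m,\beta).
\]
The singular value decomposition shows that $\|\kappa(A')\|\leq\|A'\|_1$ for any $A'$. Together with \eqref{eq osc} and the Lichnerowicz formula, this yields
\[
\|D_tu\|^2\geq\bigl(t(E(m)-2\eta)-C\bigr)\|u\|^2.
\]
Take $\eta=E(m)/4$. Since $D_tu=\chi D_ts+c(d\chi)s$, we find that for large $t$,
\[
\|\chi s\|^2\leq C't^{-1}\bigl(\|D_ts\|_T^2+\|s\|_T^2\bigr).
\]
Finitely many such functions $\chi$ control the norm of $s$ on an invariant neighbourhood of $Z$. On its complement, the same bound follows from \eqref{eq est}. So if $D_ts=0$, then $\|s\|_T^2\leq C''t^{-1}\|s\|_T^2$, and $s=0$ for large $t$.
\end{proof}

\subsection{Collapsing the orbits}

Fix an invariant metric $g$ and a family of inner products. Let $\sigma_m\colon\kg\to T_mM$ be the map $X\mapsto v^X_m$. For $\varepsilon>0$, consider the Cheeger deformation
\[
g_\varepsilon(y,y')=g\bigl((1+\varepsilon^{-2}\sigma\sigma^*)^{-1}y,y'\bigr).
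\]
This is a smooth invariant metric, also where the dimension of the orbits jumps. The normal space $\nu_m=\ker\sigma_m^*$ to the orbit is the same for $g_\varepsilon$ and $g$, and the two metrics agree on it. Furthermore,
\begin{equation}\label{eq collapse}
\|\sigma_mX\|_{g_\varepsilon}\leq\varepsilon\|X\|_m.
\end{equation}

\medskip\noindent\emph{Proof of Proposition \ref{prop vanishing}.}
Let $m\in Z$, and let $P$ be the orthogonal projection onto $\nu_m$. We have $A=S+\sigma_m\circ d\psi_m$. Since $v$ vanishes along the orbit of $m$, we also have $A=AP$. Hence
\[
A=SP+F,\qquad F:=\sigma_m\circ d\psi_m\circ P.
\]
We compute trace norms with respect to $g_\varepsilon$. By \eqref{eq collapse} and cocompactness, $\|F\|_1\leq C\varepsilon$ on $Z$, with $C$ independent of $\varepsilon$.

The endomorphism $S$ is skew-adjoint for every invariant metric, and commutes with $P$. By equivariance, $\beta=\psi(m)$ is central in $\kg_m$. Therefore,
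\[
\|SP\|_1=\tr_{T_mM}|\beta|-\tr_\kg|\beta|,\qquad\|SP-\tfrac12S\|_1=\tfrac12\tr_{T_mM}|\beta|.
\]
It follows that
\[
E(m)\geq2d(m,\psi(m))-2C\varepsilon.
\]
The function $d(m,\psi(m))$ is continuous and invariant on $Z$, so it has a positive minimum. For small $\varepsilon$, Lemma \ref{lem local} applies to any complete invariant metric that equals $g_\varepsilon$ near $Z$. The index does not depend on the metric.
\hfill$\square$

\section{Localisation in the symplectic setting}

\subsection{Isotropy weights}

If a compact group acts symplectically on a vector space $V$, then an element $\beta$ of its Lie algebra has eigenvalues $iw_j$ with respect to an invariant compatible complex structure. We call the $w_j$ its \emph{weights}, and write
\[
w^\pm(V,\beta)=\sum_j\max(\pm w_j,0),\qquad\text{so that}\quad w^++w^-=\tfrac12\tr_V|\beta|.
\]
For $\beta\in\kg_m$, the Hessian of $\langle\mu,\beta\rangle$ at $m$ is $-\sum_jw_j|z_j|^2$.

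\begin{lemma}\label{lem weights}
Let $\beta\in\kg_m$ and $\xi=\mu(m)$. Then
\begin{align}
d(m,\beta)&=\langle\xi,\beta\rangle+w^+(T_mM,\beta)-\tfrac12\tr_\kg|\beta|\label{eq d1}\\
&\geq\langle\xi,\beta\rangle-w^-(\kg/\kg_\xi,\beta)-\tfrac12\tr_{\kg_m}|\beta|.\label{eq d2}
\end{align}
If $\xi=B(\gamma,\cdot)$ with $\gamma=\bar\beta\in\kk$, then $\kg/\kg_\xi=[\gamma,\kk]\oplus[\gamma,\kp]$. The weights are positive on the first summand and negative on the second. In particular, $w^-(\kg/\kg_\xi,\beta)=\frac12\tr_\kp|\gamma|$.
\end{lemma}

\begin{proof}
The determinant line bundle is $L^2\otimes\det T^{1,0}M$. So $\ell(m,\beta)=\langle\xi,\beta\rangle+\frac12\sum_jw_j$, which gives \eqref{eq d1}.

The Witt--Artin decomposition \cite[Section 7.1]{OR} is a $G_m$-invariant symplectic splitting
\[
T_mM=\kg/\kg_\xi\oplus(\km\oplus\km^*)\oplus V,\qquad\km=\kg_\xi/\kg_m,
\]
whose first summand is tangent to the orbit. We have $w^+(\km\oplus\km^*,\beta)=\frac12\tr_\km|\beta|$ and $w^+(V,\beta)\geq0$. This gives \eqref{eq d2}.

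In the last situation, the two summands are symplectically orthogonal. Along the orbit, the Hessian of $\langle\mu,\beta\rangle$ is
\[
X\mapsto B(\gamma,[\bar X,[\bar X,\gamma]])=-B([\bar X,\gamma],[\bar X,\gamma]).
\]
This is negative on $[\gamma,\kk]$ and positive on $[\gamma,\kp]$.
\end{proof}

The ideal $\kn$ acts trivially on the composition factors of the adjoint representation. So $\tr_\kg|X|$ depends only on $\bar X$. All Cartan involutions are conjugate under $G^0$, so there is a constant $C_0$ such that for all $X$ and $\theta$,
\begin{equation}\label{eq C0}
\tr_\kg|X|\leq C_0|X|_\theta.
\end{equation}

\begin{lemma}\label{lem critical}
The set of critical points is closed, and the coadjoint orbit through $\mu(m)$ is locally constant on it.
\end{lemma}

\begin{proof}
It is enough to work in a linear slice at a point $m$. Closedness follows from the inclusion in \eqref{eq slice}. Suppose $m$ and a point $m'$ of the slice are critical, with associated elements $\gamma$ and $\gamma'$. The form $B$ is positive definite on $\bar\kg_m$, and by \eqref{eq slice}, $\gamma'$ is the orthogonal projection of $\gamma$ onto $\bar\kg_{m'}$. The group $G_m$ fixes $\gamma$, and has finitely many orbit types in the slice. So $B(\gamma-\gamma',\gamma-\gamma')$ takes finitely many values. By continuity of $\mu$, it is zero for $m'$ near $m$.
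\end{proof}

\subsection{Rescaling along the nilradical}

Choose a Cartan family, and let $\psi'$ be the corresponding dual of $\mu$. Let $\psi_\kn\colon M\to\kn$ be the dual of $\mu|_\kn$. For $\Lambda>0$, set
\[
\psi'_\Lambda=\psi'+\Lambda\psi_\kn.
\]

\begin{lemma}\label{lem limits}
Suppose that $\Lambda_k\to\infty$, that $m_k\to m$, and that $\beta_k:=\psi'_{\Lambda_k}(m_k)$ lies in $\kg_{m_k}$.
\begin{enumerate}
\item If $\mu(m)$ vanishes on $\kg_m\cap\kn$, then $m$ is critical.
\item If $d(m_k,\beta_k)\leq0$ for all $k$, then $m$ is critical, and $\mu(m)$ is zero or lies in a small orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
After translating by elements tending to the identity, we may assume that the $m_k$ lie in a linear slice at $m$. Then $\beta_k\in\kg_m$. Since $\psi_\kn$ takes values in $\kn$,
\[
\bar\beta_k\to\gamma:=\overline{\psi'(m)}\in\bar\kg_m.
\]
Write $\xi=\mu(m)$. If $\psi_\kn(m)=0$, then $\xi\in\kl^*$, and $\xi=B(\theta_m\gamma,\cdot)=B(\gamma,\cdot)$. So $m$ is critical in that case.

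The element $\psi_\kn(m)=\lim\beta_k/\Lambda_k$ lies in $\kg_m\cap\kn$. Under the first hypothesis, $\|\psi_\kn(m)\|^2=\langle\xi,\psi_\kn(m)\rangle=0$, which proves the first claim.

Under the second hypothesis, \eqref{eq d1} gives
\[
\Lambda_k\|\psi_\kn(m_k)\|^2\leq\langle\mu(m_k),\beta_k\rangle\leq\tfrac12\tr_\kg|\beta_k|.
\]
The right hand side is bounded, by \eqref{eq C0}. So again $\psi_\kn(m)=0$, and $m$ is critical.

The segment from $m$ to $m_k$ is fixed by $\beta_k$, and the weights of $\beta_k$ on $TM$ and $L$ are constant along it. So by \eqref{eq d2},
\[
0\geq d(m_k,\beta_k)=d(m,\beta_k)\geq\langle\xi,\beta_k\rangle-w^-(\kg/\kg_\xi,\beta_k)-\tfrac12\tr_{\kg_m}|\beta_k|.
\]
The sequence $(\beta_k)$ may be unbounded. But elements of $\kg_m\cap\kn$ are annihilated by $\xi$, and are central in $\kg$, being both nilpotent and semisimple. So the right hand side is a continuous function of $\bar\beta_k\in\bar\kg_m$. Its last term tends to zero, because $G_m$ fixes $\gamma$. By Lemma \ref{lem weights}, we obtain $B(\gamma,\gamma)\leq\frac12\tr_\kp|\gamma|$ in the limit.
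\end{proof}

Let $\cO$ be a small orbit for which $C_\cO$ is cocompact. By Lemma \ref{lem critical} and \eqref{eq slice}, it has an invariant open neighbourhood $U_\cO$ whose closure is cocompact, contains no other critical points, and consists of points $m$ where $\mu(m)$ vanishes on $\kg_m\cap\kn$. By the first part of Lemma \ref{lem limits}, the zeroes of $v^{\psi'_\Lambda}$ in this closure lie in any given invariant neighbourhood of $C_\cO$ once $\Lambda$ is large.

\begin{definition}
For large $\Lambda$, we set $\delta(M,\cO):=\ind^G(\cE|_{U_\cO},\psi'_\Lambda)$.
\end{definition}

By Lemma \ref{lem excision}, this is independent of $\Lambda$ and $U_\cO$. It is also independent of the Cartan family. Such a family consists of Cartan involutions, inner products on $\kn$ and complements to $\kn$. So any two are joined by a path, and the proof of Lemma \ref{lem limits} is unchanged if the family varies with $k$ along a convergent sequence on that path.

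\medskip\noindent\emph{Proof of Theorem \ref{thm main}.}
After scaling the given family by a constant, we have $|X|_{\theta_m}\leq\|X\|_m$. At a critical point over a small orbit, \eqref{eq small} and \eqref{eq C0} give
\[
\|\mu(m)\|\leq B(\gamma,\gamma)^{1/2}\leq C_0/2.
\]
By properness and Lemma \ref{lem critical}, only finitely many small orbits occur, and their sets $C_\cO$ are cocompact. Choose the sets $U_\cO$ with disjoint closures.

Define a Cartan family $\|\cdot\|'$ by keeping the inner product on $\kn$ and its orthogonal complement, and using $|\cdot|_{\theta_m}$ on that complement. Then $|X|_{\theta_m}\leq\|X\|'_m\leq\|X\|_m$, and hence $\|\mu\|'\geq\|\mu\|$. Let $\chi\colon M\to[0,1]$ be invariant and cocompactly supported, and equal to $1$ on $\{\|\mu\|\leq C_0\}$ and on all sets $U_\cO$. Set
\[
\psi_\Lambda=(1-\chi)\mu^*+\chi\psi'_\Lambda.
\]
This map equals $\mu^*$ outside a cocompact set, so $Q(M)^G=\ind^G(\cE,\psi_\Lambda)$. It is itself the dual of $\mu$ for a family of inner products. For large $\Lambda$, its zeroes split into open and closed parts: the set $\mu^{-1}(0)$, the zeroes in the sets $U_\cO$, and a remainder $Z_\Lambda$, disjoint from $U_0$ and all $U_\cO$. The first parts contribute $Q(M_0)$ and the numbers $\delta(M,\cO)$. By Proposition \ref{prop vanishing}, it remains to show that $d(m,\psi_\Lambda(m))>0$ on $Z_\Lambda$ for large $\Lambda$.

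Each of the elements $X=\mu^*(m)$, $\psi'(m)$ and $\psi_\kn(m)$ satisfies
\[
\langle\mu(m),X\rangle\geq\|\mu(m)\|\,|X|_{\theta_m}.
\]
By the triangle inequality, so does $\beta=\psi_\Lambda(m)$. At a zero with $\|\mu(m)\|\geq C_0$, we conclude from \eqref{eq d1} and \eqref{eq C0} that
\[
d(m,\beta)\geq\langle\mu(m),\beta\rangle-\tfrac12C_0|\beta|_{\theta_m}\geq\tfrac12\langle\mu(m),\beta\rangle>0.
\]
Suppose now that $d\leq0$ at points $m_k\in Z_{\Lambda_k}$, with $\Lambda_k\to\infty$. These points lie in the cocompact set $\{\|\mu\|\leq C_0\}$, where $\chi=1$. After translating them and passing to a subsequence, they converge to a point outside $U_0$ and all $U_\cO$. This contradicts the second part of Lemma \ref{lem limits}.
\hfill$\square$

\section{The role of amenability}

\subsection{Non-amenable groups}

The weight $\lambda$ below is the sum of the noncompact weights in the nilradical of a $\theta$-stable parabolic subalgebra. Such sums are familiar as the highest weights of lowest $K$-types of representations with nonzero cohomology \cite{VZ}.

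\medskip\noindent\emph{Proof of Theorem \ref{thm amenable}.}
The group $G^0$ is amenable exactly if $[\kl,\kl]$ is compact. Then $\kp=0$, and there are no small orbits. So the first claim follows from Theorem \ref{thm main}.

For the second, write $\kg=\ks\oplus\kr$, where $\ks$ is a noncompact simple factor of a Levi subalgebra and $\kr$ is an ideal. Let $\ks=\kk_\ks\oplus\kp_\ks$ be a Cartan decomposition. By the assumption on the centre, $\kk_\ks$ generates a compact subgroup $K_\ks<G$. List the weights of a maximal torus of $K_\ks$ on $(\kp_\ks)_\C$, with multiplicities. Choose a sublist whose sum $\lambda=B(\gamma,\cdot)$ has maximal norm. Then $\lambda\neq0$. By maximality, a weight $\alpha$ satisfies $2(\lambda,\alpha)\geq|\alpha|^2$ if it is in the sublist, and $2(\lambda,\alpha)\leq-|\alpha|^2$ otherwise.

Let $H$ be the centraliser of $\gamma$ in $K_\ks$, and let $\kp_\pm\subset(\kp_\ks)_\C$ be the sums of the weight spaces on which $\gamma$ is positive and negative. We have just seen that $i\lambda$ is the differential of the character $\C_\lambda=\det\kp_+$ of $H$. Let $\ka$ be the centraliser of $\gamma$ in $\kp_\ks$, and set
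\[
\kq=[\gamma,\ks],\qquad W=\ka\oplus\kr,\qquad\text{so that}\quad\kg=\kh\oplus\kq\oplus W.
\]
We use this splitting to view $\lambda$ and $W^*$ in $\kg^*$. Consider
\[
M=G\times_H(\lambda+W^*),
\]
and the line bundle $L$ associated to $\C_\lambda$. The canonical one-form on $G\times(\lambda+W^*)\subset T^*G$ defines a connection on $L$, with moment map $[g,\eta]\mapsto\Ad^*(g)\eta$.

The tangent space at $[e,\eta]$ is $\kq\oplus W\oplus W^*$. The form $\omega$ pairs $W^*$ perfectly with $W$, and trivially with $\kq\oplus W^*$. So it is nondegenerate if $\eta([\cdot,\cdot])$ is nondegenerate on $\kq$. Now $\eta|_\ks=B(\gamma+Y,\cdot)$ with $Y\in\ka$. The operators $\ad\gamma$ and $\ad Y$ commute. On $\kq$, the first has nonzero imaginary eigenvalues and the second has real eigenvalues. So their sum is invertible there, and $\omega$ is symplectic.

Choose an $H$-invariant inner product on $\kg$ making the splitting orthogonal, and translate it by $G$. This family is controlled, and $\|\mu[g,\lambda+\zeta]\|^2=\|\lambda\|^2+\|\zeta\|^2$. So $\mu$ is proper, and $M_0$ is empty. On the slice, $\mu^*=\lambda^*+\zeta^*$. This is homotopic to $\zeta^*$, with zeroes only at $\zeta=0$ throughout. By Subsection \ref{sec slices} and (M1),
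\[
Q(M)^G=\sum_j(-1)^j\dim\bigl(\Wedge^j\kq^{1,0}\otimes\C_\lambda\bigr)^H.
\]
By Lemma \ref{lem weights}, $\kq^{1,0}$ is the direct sum of $\kp_-$ and a space on which $\gamma$ has positive weights. So $\gamma$ has weight zero only on the line $\det\kp_-\otimes\C_\lambda$, on which $H$ acts trivially. Hence $Q(M)^G=(-1)^{\dim\kp_-}$, while $Q(M_0)=0$.
\hfill$\square$

\medskip
In these examples, equality holds on the right in \eqref{eq small}. So that bound cannot be lowered.

\subsection{A nonempty reduced space}

\noindent\emph{Proof of Proposition \ref{prop SL2}.}
Let $K=\mathrm{SO}(2)$. Identify $\kk^*$ with $\R$ so that the weights are the integers and the roots are $\pm2$. Consider $T^*G=G\times\kg^*$, with the trivial prequantum line bundle and $\mu(g,\eta)=\Ad^*(g)\eta$. Let $U$ be the open set where $\eta$ is conjugate to some $\tau>0$ in $\kk^*$. On $U$, we have the $G$-invariant functions $\tau$ and $k=\eta|_\kk\geq\tau$, and we set
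\[
h=\tfrac12(k-\tau)-\tau+1.
\]
The flow of $\tau$ multiplies $g$ on the right by elements of the circle $G_\eta$, and the flow of $k$ is the right action by $K$. These flows commute, preserve the canonical one-form, and both equal $(g,\eta)\mapsto(-g,\eta)$ at time $\pi$. So $h$ generates a circle action, which lifts to the line bundle. It rotates $\eta|_\kp$ with weight $\pm1$. Where $\eta|_\kp=0$, it is right translation by $K$. Hence it is free.

The set $\{h\leq0\}$ lies in $\{\tau\geq1\}$, and is closed in $T^*G$. Let $M$ be the symplectic cut \cite{Lerman} obtained by removing $\{h<0\}$ and collapsing the circles in $\{h=0\}$. This is a connected, prequantised, proper Hamiltonian $G$-manifold. The cut does not affect $\mu^{-1}(0)=G$, so $Q(M_0)=1$.

There are two equivariant maps $U\to G/K$: the projection, and the map assigning to $m$ the point fixed by $G_{\mu(m)}$. The second descends to the cut. Interpolating along geodesics gives an equivariant map $M\to G/K$ that equals the projection outside the region $\{\tau\geq\frac12,\ h\leq1\}$. This map defines a Cartan family. Up to a constant factor, $\|\mu\|$ equals $\|\eta\|$ outside that region, and is at least $\tau\geq k/3$ inside it. So $\mu$ is proper.

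The action on $M$ is free outside the orbit $G/K$ on which $\eta=1\in\kk^*$. So the zeroes of $v^{\mu^*}$ consist of $\mu^{-1}(0)$ and this orbit. A slice at the orbit has coordinates $\eta|_\kp$ and $z\in\C$, where $h=|z|^2/2$. The circle acts on each with a weight of absolute value one. Since
\[
\tau=1+\tfrac12(k-\tau)-\tfrac12|z|^2
\]
increases with $\eta|_\kp$ and decreases with $z$, the weights are $-1$ and $1$. The weight on $\kg/\kk$ is $-2$, by Lemma \ref{lem weights}, and the weight on $L$ is $1$.

Near the origin of the slice, deform $\mu^*$ linearly to the positive generator of $\kk$. The pairing with $\mu$ stays positive, so no new zeroes appear. By (M2), the local index is the constant term of
\[
x\,(1-x^{-2})\Bigl(\sum_{j\geq0}x^j\Bigr)\Bigl(-\sum_{j\geq1}x^j\Bigr),
\]
which is $1$. Hence $Q(M)^G=2$.
\hfill$\square$

\medskip
The last example shows that some condition at infinity is needed in Theorems \ref{thm main} and \ref{thm amenable}, even for compact groups.

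\begin{example}
Let $G=\SU(2)\times\mathrm{U}(1)$, with weight lattice $\Z^2$ and positive root $(2,0)$. Let $H$ be the circle generated by $\beta=(-1,1)$, and consider
\[
M=G\times_H\{(y,y+2);\ y>0\}.
\]
The line bundle of weight $2$ for $H$ is a prequantum line bundle, and $M_0$ is empty. Put $\psi=\beta+\frac{y-1}{(y+2)^2}(0,1)$. Since $\langle\mu,\psi\rangle>0$, we have $\psi=\mu^*$ for some family of inner products. The zeroes lie at $y=1$. By (M1), $Q(M)^G$ is the constant term of $x^2(1-x^{-2})$, which is $-1$.
\end{example}

\section{$\Spinc$-quantisation at generic orbits}

We combine Proposition \ref{prop vanishing} with an integrality argument. It is the argument that Paradan and Vergne \cite{PV} use for compact groups, applied here to a stabiliser.

\medskip\noindent\emph{Proof of Theorem \ref{thm Spinc}.}
Let $x=(m,\xi)$ be a zero of the deforming vector field, at which $\beta:=(\mu(m)-\xi)^*$ is nonzero. By Proposition \ref{prop vanishing}, it is enough to show that $d(x,\beta)>0$.

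Let $H=G_m$, and let $W$ be the normal space at $m$ to the orbit in $M$. We have $\beta\in\kh\cap\kg_\xi$ and
\[
T_x(M\times\cO)=\kg/\kh\oplus W\oplus\kg/\kg_\xi.
\]
Since $\kg_\xi$ is Abelian, $\tr_{\kg/\kg_\xi}|\beta|=\tr_\kg|\beta|$. Hence
\begin{equation}\label{eq dSpinc}
d(x,\beta)=\|\beta\|^2-\tfrac14\tr_\kh|\beta|+\tfrac14\tr_W|\beta|.
\end{equation}

Both $\mu(m)$ and the inner product at $m$ are $H$-invariant. So the centraliser of $\beta$ in $\kh$ fixes $\xi=\mu(m)-(\beta,\cdot)_m$, and is therefore Abelian. Thus $\beta$ is regular in $\kh$, and its centraliser is a Cartan subalgebra that fixes $x$. Let $\rho$ be half the sum of the roots of $\kh$ that are positive on $\beta$. We identify $\kh$ with its dual, so that $\frac14\tr_\kh|\beta|=(\rho,\beta)$.

Let $Y$ be a positive coroot, normalised so that it generates the maximal torus, of period $2\pi$, in the corresponding homomorphism $\SU(2)\to H$. The weights of $Y$ on the spinor space at $x$ are integers. The highest one is
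\[
(\beta,Y)+\tfrac14\tr_{T_mM}|Y|+\tfrac14\tr_\kg|Y|.
\]
The last two terms are integers, because the real representations $T_mM$ and $\kg$ of $\SU(2)$ lift to their spin groups. So $(\beta,Y)$ is a positive integer. It follows that $\beta-\rho$ is dominant, and
\[
\|\beta\|^2-(\rho,\beta)=\|\beta-\rho\|^2+(\beta-\rho,\rho)\geq0,
\]
with equality only if $\beta=\rho$.

By \eqref{eq dSpinc}, we have $d(x,\beta)>0$ unless $\beta=\rho$ and $\beta$ acts trivially on $W$. In that case, $\beta$ is a nonzero element of $[\kh,\kh]$. The ideal of $\kh$ that it generates is then non-Abelian, and acts trivially on $W$. So all points near $m$ have non-Abelian stabiliser algebras, contrary to our assumption.
\hfill$\square$

\appendix

\section{Notation and conventions}\label{app}

\begin{itemize}
\item An invariant set is \emph{cocompact} if its quotient by $G$ is compact. A \emph{cutoff function} is a smooth function $\phi\geq0$ whose support meets cocompact sets in compact sets, and for which $\int_G\phi(g^{-1}m)^2\,dg=1$ for all $m$, with respect to a left Haar measure.
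\item Stabilisers are denoted by $G_m$ and $G_\xi$, and their Lie algebras by $\kg_m$ and $\kg_\xi$. A \emph{linear slice} at $m$ is a slice that is $G_m$-equivariantly identified with a ball in the normal space to the orbit.
\item If $X$ acts on a real vector space $V$, then $\tr_V|X|$ is the sum of the absolute values of its eigenvalues on $V_\C$. The trace norm $\|A\|_1$ of an endomorphism $A$ is the sum of its singular values.
\item Clifford multiplication satisfies $c(v)^2=-\|v\|^2$. When the metric is changed, the Clifford action is transported along the positive isometry between the two metrics.
\end{itemize}

\end{document}
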